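\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Geo}{\mathfrak{Geo}}
\newcommand{\Equ}{\mathfrak{Equ}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[]{Geometrically Knotted Unknots and the Number of Polygonal Isotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are topologically unknotted polygons in three-space which cannot be deformed into a plane without adding edges, even if the edge lengths are free to vary. More precisely, for every knot type $K$ and all large $n$, the space of embedded $n$-gons has $n^{3n}e^{O(n)}$ components of type $K$, and the space of equilateral $n$-gons has $n^{2n}e^{O(n)}$. The proof rests on a rigidity theorem for polygons whose edges are densely distributed. The same method gives an equilateral open chain which cannot be straightened.
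\end{abstract}

\maketitle

\section{Introduction}

Picture a closed loop of straight rods, each able to telescope to any length and each attached to the next by a ball joint. The rods may not pass through one another, and no joint may be added. If a rope lying in the same position could be untangled, can the rods be untangled too? Calvo \cite{Calvo} recorded this as an open question. We show that the answer is no, and we determine how many different ways there are to be stuck.

We use the setting of Randell \cite{Randell} and Calvo. Listing the vertices of an $n$-gon in order gives a point of $\R^{3n}$. The embedded polygons form an open set $\Geo^{(n)}$, and those with unit edges form a subset $\Equ^{(n)}$. The components of $\Geo^{(n)}$ which represent a topological knot type $K$ are the \emph{isotopes} of $K$. An unknot is \emph{geometrically knotted} if its component contains no planar polygon.

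Calvo's classification \cite[Theorem 1]{Calvo} shows that the unknot has a single isotope for $n\le7$, while each trefoil has two for $n=6$ and the figure-eight knot has two for $n=7$. For fixed and unequal edge lengths, Cantarella and Johnston \cite{CJ} and Toussaint \cite{Toussaint} found stuck hexagonal unknots, but these come loose once the lengths may change. To our knowledge, no second component of unknots has been found in any $\Geo^{(n)}$ or $\Equ^{(n)}$. For large $n$, Kolpakov and Rivin \cite{KR} recently proved that $\Geo^{(n)}$ has at most $2(An)^{3n-12}$ components, for a constant $A$, and that these represent at least $n^{(2/3+o(1))n}$ topological types. Our main result shows that a single topological type already attains their upper bound, up to an exponential factor.

\begin{Thm}\label{main}
There are absolute constants $0<c<C$ such that the following hold for every tame knot type $K$ and every $n\ge n_0(K)$.
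\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item The number of components of $\Geo^{(n)}$ of type $K$ lies between $(cn)^{3n}$ and $(Cn)^{3n}$.
\item The number of components of $\Equ^{(n)}$ of type $K$ lies between $(cn)^{2n}$ and $(Cn)^{2n}$. At least $(cn)^{2n}$ of them lie in different components of $\Geo^{(n)}$.
\item In particular, for every large $n$ there is an equilateral $n$-gon which is topologically unknotted and geometrically knotted.
\end{enumerate}
\end{Thm}

The proof uses compactness and gives no numerical value for $n_0(K)$. The least $n$ for which a geometrically knotted unknot exists remains unknown.

Section \ref{rigid} shows that a polygon with sufficiently dense edges can move only by approximately projective transformations. It uses the classical M\"obius net; a related rigidity theorem for limits of planar order types is due to Goaoc, Hubard, de Joannis de Verclos, Sereni and Volec \cite{GHJSV}. Section \ref{build} constructs such polygons in every knot type. Section \ref{count} counts their components by means of signs of determinants, an approach familiar from the enumeration of order types \cite{GP}. Section \ref{chains} treats open chains.

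\section{Projective Rigidity of Dense Polygons}\label{rigid}

Segments are oriented, and an edge of a polygon may be taken with either orientation. We write $\ell(s)$ for the projective line containing $s$. For two segments or two polygons, $|s-s'|$ or $|P-P'|$ is the largest distance between corresponding vertices. For $s=ab$ and $t=cd$, define the \emph{bracket}
\[ [s,t]=\det(b-a,\;c-a,\;d-c). \]
It vanishes exactly when $s$ and $t$ are coplanar. In the middle column, $a$ and $c$ may be replaced by any points of the two lines. Replacing a segment by another on the same oriented line multiplies the bracket by a positive number.

Fix $L\ge100$ and $0<\eta\le\frac14$. The number $\delta>0$ will be sufficiently small in terms of $L$ and $\eta$, and the constants in $O(\delta)$ depend on nothing else. Consider the open boxes
\[ U_1=(-L,-0.6)\times(-L,L)^2,\qquad U_2=(0.6,L)\times(-L,L)^2, \]
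and let $\cS(U_i)$ be the set of unit segments with midpoint in $U_i$.

Two segments \emph{cross with margin $\eta$} if they have a common point at distance at least $\eta$ from all four endpoints, and the sine of their angle is at least $\eta$. We say that $s$ and $t$ \emph{nearly cross} if $|s-s_0|<\delta$ and $|t-t_0|<\delta$ for some such pair $s_0,t_0$. If we move two segments which cross at $x$ with margin $\eta$ by $O(\delta)$, they still pass within $O(\delta)$ of $x$, at an angle with sine at least $\eta/2$. This gives the following fact.

\begin{Lem}\label{cross}
Let $s,t$ cross at $x$ with margin $\eta$, and let $s',t'$ be coplanar segments at distance $O(\delta)$ from them. Then $s'$ and $t'$ meet in a single point, which is interior to both and within $O(\delta)$ of $x$.
\end{Lem}

We first study the object which will arise as a limit of deformations. Let $U$ be one of the boxes, and let $\cR$ be a compact set of pairs of segments. Call $s'$ a \emph{partner} of $s$ if $(s,s')\in\cR$. Assume that:
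\begin{enumerate}\renewcommand{\labelenumi}{(R\arabic{enumi})}
\item $|s-s'|\le2\delta$ for every partner $s'$ of $s$;
\item every $s\in\cS(U)$ has a partner;
\item $[s,t]\,[s',t']\ge0$ whenever $s,t$ nearly cross and $s',t'$ are their partners.
\end{enumerate}
A segment may have many partners, and no continuity is assumed.

\emph{Step 1: a choice of partners which preserves intersections.}
Choose a partner $\phi_0(s)$ for each $s\in\cS(U)$. Put $u_k=(k^{-1},k^{-2},k^{-3})$ and
\[ \phi(s)=\lim_k\phi_0(s+u_k), \]
the limit being taken along a fixed nonprincipal ultrafilter. Since $\cR$ is compact, $\phi(s)$ is a partner of $s$.

Suppose that $s,t\in\cS(U)$ cross with margin $\eta$. Then $[s+u_k,t+u_l]=\nu\cdot(u_l-u_k)$ for some vector $\nu\ne0$. The numbers $\nu\cdot u_k$ tend to zero and eventually have a constant nonzero sign $\sigma$. So this bracket has sign $\sigma$ when $k\gg l\gg1$, and sign $-\sigma$ when $l\gg k\gg1$. Apply (R3) and take the two limits in both orders. We obtain $[\phi(s),\phi(t)]=0$, so $\phi(s)$ and $\phi(t)$ meet by Lemma \ref{cross}.

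\emph{Step 2: a map on points.}
Fix $x\in U$, and let $s_u$ be the unit segment with midpoint $x$ and direction $u$. For $u\perp v$, let $p(u,v)$ be the point where $\phi(s_u)$ meets $\phi(s_v)$. Three lines which meet in pairs and have independent directions are concurrent. Hence $p(u,v)=p(u,v')$ whenever $v,v'\perp u$ and $|v\times v'|\ge\frac12$. By passing through a third direction we can drop the last condition. So $p(u,v)$ depends only on $u$, and by symmetry only on $v$. Any two directions have a common perpendicular, so $p(u,v)$ is a single point $f(x)=x+O(\delta)$.

Suppose that $t\in\cS(U)$ contains $x$ within $\frac14$ of its midpoint. Applying concurrency to $t$ and two segments $s_u,s_v$ perpendicular to $t$ and to each other, we find that
\begin{equation}\label{online}
f(x)\in\ell(\phi(t)).
\end{equation}
In particular, $f$ preserves collinearity on every subset of $U$ of diameter at most $\frac14$.

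\emph{Step 3: a M\"obius net.}
Let $T\subset U$ be a tetrahedron with vertices $x_0$ and $x_0\pm e_i/8$, $i=1,2,3$, for some choice of three signs. The interiors of these tetrahedra cover $U$. Let $g_T$ be the projective transformation which agrees with $f$ at the vertices and the centroid of $T$. It has a matrix of the form $I+O(\delta)$. The map $\tilde f=g_T^{-1}f$ preserves collinearity on $T$; let $F\subset T$ be its set of fixed points. If two distinct lines each contain two points of $F$ and meet at a point of $T$, then that point is in $F$.

Every point of a face $abc$ lies on a segment from $a$ to a point of $bc$, so $\tilde f$ maps each face into its own plane. The centroid of a face lies on the line through the opposite vertex and the centroid of $T$. It is therefore in $F$, and hence so are the midpoints of the edges of $T$. Now suppose that a triangle has its vertices and the midpoints of its sides in $F$. Its medians meet its three midlines at their midpoints, and the lines joining these three points meet the sides at the six quarter points. Thus the four triangles of the midpoint subdivision have the same property. By induction, $F\cap\partial T$ is dense in $\partial T$.

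Let $\cS_T$ be the set of unit segments with midpoint interior to $T$. Call $t\in\cS_T$ \emph{good} if $\ell(\phi(t))=g_T\ell(t)$. By \eqref{online}, $t$ is good if its line contains two points of $F$. So the good segments are dense in $\cS_T$.

\emph{Step 4: arbitrary partners.}
Let $s'$ be a partner of a segment $s$ which crosses some $t\in\cS_T$ with margin $\eta$. Let $t_1\in\cS_T$ be close to $t$ and meet $s$. We can approach $t_1$ by good segments having positive bracket with $s$, and also by good segments having negative bracket with $s$. By (R3) and compactness, $t_1$ has partners $t^+,t^-$ on the line $g_T\ell(t_1)$ with
\[ [s',t^+]\ge0\ge[s',t^-]. \]
By (R1), $t^+$ and $t^-$ have the same direction, so both brackets vanish. Hence the line $g_T^{-1}\ell(s')$ meets $\ell(t_1)$. For each $y\in s$ close to the crossing point, it therefore meets an open set of lines through $y$, and so it contains $y$. We conclude that $\ell(s')=g_T\ell(s)$.

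Applying this to the segments $s_u$ shows that $f=g_T$ on the interior of $T$. Since $U$ is connected, all the $g_T$ are one transformation $g$. Finally, suppose that $s$ contains a point $x\in\overline U$ at distance at least $\eta$ from its ends. The unit vectors $u$ with $x+u/10\in U$ include all those in an open orthant. One of them makes an angle with $s$ whose sine is at least $\frac12$. The unit segment with direction $u$ and midpoint $x+u/10$ then crosses $s$ with margin $\eta$, so Step 4 applies to $s$. We have proved the following.

\begin{Prop}\label{limit}
If $\cR$ satisfies (R1)--(R3), there is a projective transformation $g$, with matrix $I+O(\delta)$, such that $\ell(s')=g\,\ell(s)$ whenever $(s,s')\in\cR$ and $s$ contains a point of $\overline U$ at distance at least $\eta$ from its ends.
\end{Prop}

The two boxes will give two transformations, and we need a device which forces them to agree. In the plane $z=0$, the \emph{left blade} is the arc of two unit \emph{legs} with tip $(0.04,0,0)$ and feet
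\[ (0.04-\cos\alpha,\,-\sin\alpha,\,0),\qquad \alpha=30^\circ,\ 45^\circ. \]
The \emph{right blade} is its mirror image in the plane $x=0$. The left feet lie in $U_1$ and the right feet in $U_2$. Each left leg crosses each right leg, and the four crossing points are distinct and interior to the legs. Take five copies of this figure, in the planes $z=1,\dots,5$. Move each copy by a very small rigid motion, so that no four of the resulting planes $\Pi_1,\dots,\Pi_5$ have a common point in $\R P^3$. These blades are fixed from now on.

A polygon or polygonal arc is \emph{$\eta$-regular} if each of its angles has sine greater than $\eta$, and each of its edges has length less than $2$ and contains a point of $U_1\cup U_2$ at distance greater than $\eta$ from both ends. We take $\eta$ so small that the blades are $\eta$-regular and their legs cross with margin $\eta$. A polygon is \emph{$\epsilon$-dense} if:
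\begin{enumerate}\renewcommand{\labelenumi}{(D\arabic{enumi})}
\item every segment in $\cS(U_1)\cup\cS(U_2)$ is at distance less than $\epsilon$ from an edge;
\item for each left leg $s$ and right leg $t$ in the same $\Pi_j$, there are edges $e^+,e^-$ at distance less than $\epsilon$ from $s$, and an edge $e$ at distance less than $\epsilon$ from $t$, with $[e^+,e]>0>[e^-,e]$.
\end{enumerate}

Write $\hat x=(x,1)\in\R^4$. A projective transformation is \emph{admissible} for a polygon $Q$ if it has a matrix $M$ such that $\det M>0$ and the last coordinate of $M\hat q$ is positive for every vertex $q$. It then maps $Q$ homeomorphically onto a polygon and preserves the signs of all brackets of edges. For $P\in\Geo^{(n)}$, consider the open set
\[ \cN_\delta(P)=\{Q\in\Geo^{(n)}:\ |gQ-P|<\delta\text{ for some $g$ admissible for $Q$}\}. \]
Suppose that two edges of $P$ nearly cross and that $Q\in\cN_{2\delta}(P)$. If the corresponding edges of $Q$ were coplanar, then $gQ$ would not be embedded, by Lemma \ref{cross}. Hence:
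\begin{equation}\label{signs}
\parbox{0.85\textwidth}{if two edges of $P$ nearly cross, their bracket keeps a constant nonzero sign along every path in $\cN_{2\delta}(P)$.}
\end{equation}

We also need to know that, if $P$ is $\delta$-dense,
\begin{equation}\label{closure}
\text{the closure of $\cN_\delta(P)$ in $\Geo^{(n)}$ lies in $\cN_{2\delta}(P)$.}
\end{equation}
Let $Q_k\to Q\in\Geo^{(n)}$ with $|g_kQ_k-P|<\delta$. Passing to a subsequence, we may assume that $g_kQ_k\to R$, and that the matrices of $g_k^{-1}$, positively scaled to norm one, converge to a matrix $M\ne0$. Let $\lambda$ be the affine function given by the last row of $M$. The vertices of $R$ and $Q$ satisfy
\[ M\hat r_i=\lambda(r_i)\,\hat q_i,\qquad\lambda(r_i)\ge0. \]
If $M$ is invertible, then $\det M>0$ and every $\lambda(r_i)>0$. So $M^{-1}$ is admissible for $Q$, and $Q\in\cN_{2\delta}(P)$.

Suppose instead that $M$ is singular. By (D1), the convex hull of $R$ contains the ball of radius $10$ about the center $o$ of $U_1$. Since $M\neq0$, the function $\lambda$ is not identically zero, and so it is positive inside this ball. A nonzero vector in $\ker M$ thus represents a point $Z\in\R P^3$ outside the open ball. Take unit segments $s,t$ with midpoint $o$, perpendicular to each other and to the line $oZ$. Then $R$ has edges within $2\delta$ of $s$ and $t$. Their projections from $Z$ to the plane of $s$ and $t$ meet, by Lemma \ref{cross}. So these two edges have interior points with the same image under $M$. The corresponding edges of $Q$ then meet at interior points, which is impossible. This proves \eqref{closure}.

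Now suppose that for every large $k$ there is an $\eta$-regular, $\frac1k$-dense embedded polygon $P_k$ whose component is not contained in $\cN_\delta(P_k)$. The number of edges may depend on $k$. Follow a path from $P_k$ to its first point $Q_k$ outside $\cN_\delta(P_k)$. By \eqref{closure}, the path up to and including $Q_k$ lies in $\cN_{2\delta}(P_k)$. Let $R_k$ be an admissible image of $Q_k$ with $|R_k-P_k|<2\delta$. The pairs of corresponding edges of $P_k$ and $R_k$ form finite subsets of a fixed compact set of pairs of segments. Pass to a subsequence along which these subsets have a Hausdorff limit $\cR$.

Condition (R1) is clear, (R2) follows for both boxes from (D1), and (R3) follows from \eqref{signs}. Proposition \ref{limit} gives transformations $g_1$ and $g_2$ for the two boxes.

Let $s$ be a left leg and $t$ a right leg in $\Pi_j$. By (D2) and \eqref{signs}, there are partners $s^+,s^-$ of $s$ and $t'$ of $t$ with $[s^+,t']\ge0\ge[s^-,t']$. Both $s^\pm$ lie on $g_1\ell(s)$ and have the same direction, so both brackets vanish. Thus $g_2\ell(t)$ meets $g_1\ell(s)$, within $O(\delta)$ of the point $s\cap t$. Using both left legs, we find two distinct points of $g_2\ell(t)$ in the plane $g_1\Pi_j$. Using both right legs, we get $g_2\Pi_j=g_1\Pi_j$. So $g_1^{-1}g_2$ preserves five planes in general position, and $g_1=g_2=:g$.

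Let $(p,p')$ be any subsequential limit of pairs of corresponding vertices of $P_k$ and $R_k$. Along a further subsequence, the two edges of $P_k$ at the vertex converge to segments $s,t$. By regularity these are not parallel, and Proposition \ref{limit} applies to each. Hence
\[ p'\in g\,\ell(s)\cap g\,\ell(t)=\{gp\}. \]
The matrix of $g^{-1}$ is $I+O(\delta)$, and the $R_k$ lie in a ball whose radius depends only on $L$. So $g^{-1}$ is admissible for $R_k$, and $|g^{-1}R_k-P_k|\to0$. This contradicts $Q_k\notin\cN_\delta(P_k)$, and proves the following theorem.

\begin{Thm}\label{rigidity}
Given $L$, $\eta$ and a sufficiently small $\delta$, there is an $\epsilon>0$, independent of $n$, with the following property. If $P\in\Geo^{(n)}$ is $\eta$-regular and $\epsilon$-dense, then its component lies in $\cN_\delta(P)$. In particular, this component contains no planar polygon, and the bracket of any two nearly crossing edges of $P$ has a constant nonzero sign on it.
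\end{Thm}

\section{Dense Polygons of a Given Knot Type}\label{build}

We need three elementary constructions. The first joins prescribed segments by regular arcs.

Let $U$ be one of the boxes. At each $y\in U$ there is an open set of pairs of unit vectors $u,v$, at an angle of $60^\circ$, such that the triangle $\langle y,y+u,y+v\rangle$ and the rhombus $\langle y,y+u,y+u+v,y+v\rangle$ lie in $U$. We will use repeatedly the fact that, if the two edges at a vertex are not parallel, a small motion of their far ends can be compensated by a proportionally small motion of the vertex which restores both lengths. Indeed, the two spheres involved meet transversely. In particular, every point near $y$ is joined to $y+v$ by two unit steps in $U$. Since $U$ is connected, any two of its points are joined by unit steps in $U$.

Now let $x,x'$ be at distance at most $\frac12$ from $U$, and prescribe two directions at each. From each of these points we can take a unit step into $U$ which is not parallel to the prescribed directions. Join the ends of these steps, and insert generic triangles at the interior vertices. This gives an arc $x_0\dots x_p$ from $x$ to $x'$, with $p\ge6$ and no two consecutive edges parallel. Inserting copies of one generic triangle and one generic rhombus at $x_3$ adds any number of edges greater than five, and creates only finitely many new segments and angles. After moving $x_1$ and $x_{p-1}$, the same arcs serve for all nearby endpoints and directions. The set of possible endpoints and directions is compact, so we obtain uniform constants.

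\begin{Lem}\label{connect}
There are $p_0$ and $\eta_0>0$, depending only on $L$, with the following property. For $x,x'$ as above and any $p\ge p_0$, there is an $\eta_0$-regular arc of $p$ unit edges from $x$ to $x'$, not necessarily embedded, whose interior vertices lie in $U$ and whose end edges make angles of sine greater than $\eta_0$ with the prescribed directions.
\end{Lem}

Next consider an arc $x_0\dots x_p$ of $p\ge3$ unit edges, with $x_0\neq x_p$ and no two consecutive edges parallel, and a finite union of segments $E$. Perturb the directions of the first $p-2$ edges in turn, so that each misses $E$, the point $x_p$ and the earlier edges, except at its initial point. Then $x_{p-1}$ is free to move on a circle, and the last two edges sweep out two cones. A segment which meets a cone in infinitely many points lies on one of its generators. So only finitely many positions of $x_{p-1}$ produce an unwanted intersection.

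\begin{Lem}\label{generic}
Such an arc has arbitrarily small perturbations, with unit edges and the same ends, which are embedded and miss $E$ except possibly at their ends.
\end{Lem}

The third construction is a connected sum. Let $Y,Y'$ be disjoint embedded polygons. Let $A$ be an embedded arc from a vertex $a$ of $Y$ to a vertex $a'$ of $Y'$, otherwise disjoint from both. Assume that no two adjacent edges of the graph $G=Y\cup A\cup Y'$ are parallel. Assume also that some piecewise linear sphere separates $Y$ from $Y'$ and meets $G$ transversely in a single point, interior to an edge of $A$.

Choose a vector $w$ which is independent of the directions of every pair of adjacent edges of $G$. For small $\theta>0$ the band $A+[0,\theta]w$ is embedded, since consecutive parallelograms lie in different planes and the others stay apart. Let $y$ be a neighbor of $a$ in $Y$. Replace the edge $ay$ by the path $a,\ a+\theta w,\ y_\theta$, where $y_\theta=y+O(\theta)$ is chosen so that both edges at $y$ keep their lengths. By the choice of $w$, the thin triangle spanned by this path is not pierced, so the knot type is unchanged. For the same reason, the band meets the new polygon only in its short edge. Do the same at $a'$, delete the two short edges, and insert $A$ and $A+\theta w$. The result is a band sum whose band crosses the separating sphere in a single arc, and hence is a connected sum. Write $|Y|$ for the number of edges of $Y$.

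\begin{Lem}\label{sum}
Under these assumptions there is a polygon of type $Y\#Y'$ with $|Y|+|Y'|+2|A|$ edges, obtained by splitting each vertex of $A$ in two. Its edges have the same lengths as the corresponding edges of $G$ and are arbitrarily close to them. The angles of $Y$ at $a$ and of $Y'$ at $a'$ are replaced by the angles which their edges make with $A$.
\end{Lem}

Now fix a tame knot type $K$. Let $Y_K$ be a polygon of type $K$ with unit edges, no two consecutive ones parallel. One is obtained by inscribing a fine equilateral polygon in a smooth representative with nowhere vanishing curvature, and rescaling. Choose $L$ so large that $Y_K$ can be placed in $U_2$. The \emph{bridge} is the arc from $(-\frac{\sqrt3}2,-\frac12,0)$ through the origin to $(\frac{\sqrt3}2,-\frac12,0)$. Choose $\eta\le\eta_0$ as in Section \ref{rigid}, and so small that $Y_K$ and the bridge are $\eta$-regular. Then fix $\delta$, and a small $\epsilon$ as in Theorem \ref{rigidity}.

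Call an embedded unknot $Y\subset U_1$ with a marked vertex $a$ \emph{prepared} if it is $\eta$-regular, except that the two edges at $a$ are only required not to be parallel. Given such a $Y$, list the following pieces in order:
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item a finite subset of $\cS(U_1)$ which comes within $\epsilon/2$ of every member;
\item for each $j$, the two translates of the left blade in $\Pi_j$ by $\epsilon/2$ in the directions normal to $\Pi_j$;
\item the bridge;
\item the five right blades;
\item a finite subset of $\cS(U_2)$ which comes within $\epsilon/2$ of every member.
\end{enumerate}
Use Lemma \ref{connect} to string these into one arc $A$ from $a$ to a vertex of $Y_K$, working in $U_1$ before the bridge and in $U_2$ after it. The prescribed directions are those of the adjoining edges. The number $|A|$ can be any integer above a bound which does not depend on $Y$. By Lemma \ref{generic}, we may assume that $G=Y\cup A\cup Y_K$ is embedded.

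To find the separating sphere, let
\[ B_1=[-L-1,-0.05]\times[-L-1,L+1]^2, \]
and let $B_2$ be its mirror image. Let $W_i$ be the union of $B_i$ with the filled triangles spanned by the blades of $A$ whose feet lie in $U_i$. Then $W_1$ contains the part of $G$ before the bridge, and $W_2$ contains the part after it.

The fifteen triangles are pairwise disjoint and miss the bridge. Before the perturbation this holds because the three triangles near each $\Pi_j$ lie in distinct parallel planes, and it persists under a small perturbation. The tips of the left blades have first coordinate less than $0.05$, so the left triangles miss $B_2$. Likewise the right triangles miss $B_1$. Hence $W_1\cap W_2=\emptyset$, and the bridge meets $W_1$ in an initial part of its first edge. Each left triangle collapses onto its convex intersection with $B_1$, so $W_1$ is collapsible. A thin regular neighborhood of $W_1$ is therefore a ball \cite[Chapter 3]{RS}, and its boundary meets $G$ in a single point of the bridge.

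Lemma \ref{sum} now gives a polygon of type $K$. Regularity and density are open conditions, so this polygon is $\eta$-regular and $\epsilon$-dense; condition (D2) comes from the pieces (ii) and (iv).

\begin{Prop}\label{cage}
There is an $n_1=n_1(K)$ with the following property. If $Y$ is prepared, $n\ge|Y|+n_1$, and $n\equiv|Y|+|Y_K|\pmod2$, then there is an $\eta$-regular, $\epsilon$-dense $P\in\Geo^{(n)}$ of type $K$ which contains an arbitrarily close copy of each edge of $Y$. If $Y$ has unit edges, so does $P$.
\end{Prop}

Taking $K$ to be the unknot and $Y$ to be a unit triangle or square, we obtain Theorem \ref{main}(iii) from Theorem \ref{rigidity}.

\section{Nested Helices and the Number of Isotopes}\label{count}

To prove the lower bounds, we construct prepared unknots with many different patterns of signs on nearly crossing edges. The two cases are treated together. Put $\kappa=1$ for $\Geo^{(n)}$ and $\kappa=0$ for $\Equ^{(n)}$, and let $D=2+\kappa$. Throughout, $n$ is large.

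Identify $\R^3$ with $\mathbb C\times\R$. Let $h=1/(10n)$ and $\rho=\sqrt{(1-h^2)/3}$, and define
\[ v_r=\bigl(\rho e^{2\pi ir/3}(1+i\kappa rh),\ rh\bigr),\qquad d_r=v_{r+1}-v_r,\qquad b_r=\bigl(i\kappa\rho e^{2\pi ir/3},\ 1\bigr). \]
For $100\le N\le n$, the \emph{helix} $H_N$ is the arc $v_0\dots v_N$. Its height is strictly increasing, and its angles are close to $60^\circ$. Its edges have lengths close to $1$, and exactly $1$ if $\kappa=0$. The edges $v_rv_{r+1}$ with $r\equiv j\pmod3$ form \emph{side $j$}.

Let $\nu_j=(e^{\pi i(2j+1)/3},0)$ and $\tau_j=(ie^{\pi i(2j+1)/3},0)$. Expanding, we find that the point $(\frac12-x)v_r+(\frac12+x)v_{r+1}$ on side $j$ is $\Phi_j\bigl(x,(r+\frac12)h\bigr)$, where
\begin{gather*}
\Phi_j(x,y)=\rho\bigl(\tfrac12-\tfrac{\sqrt3}4\kappa h-\sqrt3\,\kappa xy\bigr)\nu_j+xX_j+yS_j,\\
X_j=\rho\bigl(\sqrt3+\tfrac12\kappa h\bigr)\tau_j+he_3,\qquad S_j=\tfrac12\kappa\rho\,\tau_j+e_3.
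\end{gather*}
The vectors $X_j,S_j$ are independent and perpendicular to $\nu_j$. Let $\sigma_j$ be the linear reflection which fixes $\nu_j$ and exchanges their directions. With $\mu=|S_j|/|X_j|\in(0.9,1.1)$, we have
\[ \sigma_j\Phi_j(x,y)=\Phi_j(\mu y,\,x/\mu). \]
So $\sigma_j$ carries side $j$ into the other ruling of the same surface. Since $0\le(r+\frac12)h\le\frac1{10}$, every edge on side $j$ of $\sigma_jH_{N'}$ crosses every edge on side $j$ of $H_N$ with margin $\frac14$. Put $m=\lfloor N'/3\rfloor$. The first $m$ edges on side $j$ of $\sigma_jH_{N'}$ lie on lines $\Phi_j(x_l,\cdot)$ with $x_1<\dots<x_m$. Their directions are $b(x_l)$, where
\[ b(x)=S_j-\sqrt3\,\kappa\rho x\,\nu_j=(\tfrac12-x)b_r+(\tfrac12+x)b_{r+1}\qquad(r\equiv j). \]

Given vectors $\xi_2,\dots,\xi_{N-2}$ and a small $\theta>0$, form a \emph{strand} by moving $v_r$ to $v_r+\theta\xi_r$ for $2\le r\le N-2$. If $\kappa=0$, we take the $\xi_r$ horizontal, and then restore unit lengths by changing the heights of $v_3,\dots,v_{N-2}$ in turn and by moving $v_1$ and $v_{N-1}$. For fixed $n$ and $\xi$ these corrections are $O(\theta)$, since $h>0$. In both cases the strand has the same ends as $H_N$, and its height is still strictly increasing.

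The \emph{children} of $H_N$ are the six helices $\sigma_jH_{N'}+\iota\theta\nu_j$, where $j\in\{0,1,2\}$ and $\iota\in\{0,1\}$. For $2\le r\le N-3$ and $r\equiv j$, we compare the $r$th edge of a strand with the first $m$ edges on side $j$ of the two children with index $j$. We call these its $2m$ \emph{test edges}. Up to a positive factor, the brackets are
\begin{equation}\label{linear}
\theta\bigl(\iota\gamma-q_r(x_l)\bigr)+O(\theta^2),
\end{equation}
where $\gamma=\det(X_j,\nu_j,S_j)\ne0$ and
\[ q_r(x)=\det\bigl(d_r,\ (\tfrac12-x)\xi_r+(\tfrac12+x)\xi_{r+1},\ b(x)\bigr). \]
When $\kappa=0$ the changes of height do not affect \eqref{linear}, because $b(x)=e_3$.

We claim that $q_2,\dots,q_{N-3}$ can be arbitrary polynomials of degree less than $D$. The vectors $d_r,d_{r+1}$ are nearly horizontal and make an angle close to $120^\circ$, so $\det(d_r,d_{r+1},b_{r+1})\neq0$. For $\kappa=0$, this allows us to prescribe $\det(d_{r-1},\xi_r,e_3)$ and $\det(d_r,\xi_r,e_3)$ independently, which proves the claim. For $\kappa=1$, the coefficients of $q_r$ in the basis $(\frac12-x)^2$, $\frac14-x^2$, $(\frac12+x)^2$ are
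\[ \det(d_r,\xi_r,b_r),\quad\det(d_r,\xi_r,b_{r+1})+\det(d_r,\xi_{r+1},b_r),\quad\det(d_r,\xi_{r+1},b_{r+1}). \]
Here $\det(d_r,b_r,b_{r+1})=\sqrt3\rho\gamma\ne0$. So $d_r\times b_r$ and $d_r\times b_{r+1}$ span $d_r^\perp$, while $d_{r+1}\times b_{r+1}\notin d_r^\perp$. Given $\xi_r$, we can therefore choose $\xi_{r+1}$ so as to prescribe the last two coefficients of $q_r$ and the first coefficient of $q_{r+1}$. The claim follows by induction.

Choose $D-1$ of the $m-1$ gaps between the $x_l$. Let $p$ be a monic polynomial of degree $D-1$ with a root in each chosen gap, and take $q_r=\lambda p$ with $\lambda\ne0$. The signs in \eqref{linear} with $\iota=0$ determine the gaps. The $l$th sign with $\iota=1$ changes when $\lambda$ passes $\gamma/p(x_l)$, and these thresholds take at least $m/2$ different values. We therefore obtain at least $\frac m2\binom{m-1}{D-1}\ge(m/10)^D$ sign vectors with no zero entry.

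\begin{Lem}\label{patterns}
For each $r$ with $2\le r\le N-3$ there is a set of at least $(m/10)^D$ vectors of $2m$ nonzero signs with the following property. For any choice of one vector for each $r$, there are $\xi_2,\dots,\xi_{N-2}$ such that, for all small $\theta>0$, the brackets of each of these edges of the strand with its test edges have the chosen signs.
\end{Lem}

We now apply this to a whole tree of helices. Put
\[ N_0=\bigl\lfloor\tfrac14(n-n^{4/5})\bigr\rfloor,\qquad N_k=\lfloor N_0/12^k\rfloor, \]
and let $k_*$ be the largest $k$ with $N_k\ge100$. Then $6^{k_*}=O(n^{3/4})$. The root of the tree is $H_{N_0}$, translated so that the origin goes to the center of $U_1$. A helix at depth $k<k_*$ is an isometric image of $H_{N_k}$, and it has six children, placed by the same isometry, with $N'=N_{k+1}$. The $\sigma_j$ are linear and we keep all further translations very small, so every helix lies within distance $2$ of the center of $U_1$.

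Each helix will be replaced by two strands. For each strand at depth less than $k_*$ and each $r$, choose a sign vector from Lemma \ref{patterns}. At depth $k_*$ take all $\xi_r=0$. We build a prepared unknot realizing all these choices.

Start with a unit triangle or square in $U_1$ with a marked vertex, chosen so that $|Y|+|Y_K|\equiv n\pmod 2$. Process the helices in a fixed order, parents before children. Every perturbation below is taken small enough to preserve the finitely many strict inequalities already imposed, including those with test edges of helices not yet processed. Let $Y$ be the current prepared unknot, with marked vertex $a$, and let $H$ be the next helix.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item Translate $H$ slightly so that it misses $Y$. By Lemmas \ref{connect} and \ref{generic}, join $a$ to the first vertex of $H$ by an arc $A$ of $p_0$ edges, so that $Y\cup A\cup H$ is embedded. Take a thin regular neighborhood of $H$. It is a ball which misses $Y$, and its boundary meets $A$ once.
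\item Form the two strands, using one value of $\theta$. Take $\theta$ so small that both strands lie inside this ball, meet $A$ only at its end, and have the chosen signs. This fixes the positions of the children of $H$.
\item Perturb the second strand so that it meets the first only at their common ends. For $\kappa=0$ use Lemma \ref{generic}, and for $\kappa=1$ use ordinary general position. The two strands form an embedded polygon $Y'$. It is unknotted, since a linear function has only one local maximum on it.
\item Replace $Y$ by the sum of $Y$ and $Y'$ along $A$, as in Lemma \ref{sum}, and mark the last vertex of $H$.
\end{enumerate}
The new polygon is an unknot. The small angles at $a$ and at the first vertex of $H$ have disappeared, so it is again prepared. When the process ends,
\[ |Y|=O(1)+\sum_{k=0}^{k_*}6^k(2N_k+2p_0)=n-n^{4/5}+O(n^{3/4}). \]
For large $n$, Proposition \ref{cage} turns $Y$ into an $\eta$-regular, $\epsilon$-dense polygon $P\in\Geo^{(n)}$ of type $K$, which is equilateral if $\kappa=0$.

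Represent each test edge by its copy in the first strand of the child. We make the combinatorial choices in the same way for all sign data, so the edges being compared carry the same labels in all the resulting polygons $P$. Each compared pair nearly crosses. By Theorem \ref{rigidity}, different sign data give different components of $\Geo^{(n)}$.

It remains to count the data. At depth $k<k_*$ there are $E_k=2\cdot6^k(N_k-4)$ edges for which a sign vector is chosen. Each has at least $(c_1n/12^k)^D$ choices, where $c_1>0$ is absolute. Moreover,
\[ \sum_{k<k_*}E_k=n-O(n^{4/5}),\qquad\sum_{k<k_*}kE_k\le2N_0\sum_{k\ge0}k2^{-k}\le n. \]
So the logarithm of the number of components obtained is at least
\[ D\sum_{k<k_*}E_k\bigl(\log(c_1n)-k\log12\bigr)\ge Dn\log(cn) \]
for an absolute $c>0$ and all $n\ge n_0(K)$. This proves the lower bounds in Theorem \ref{main}.

The upper bound for $\Geo^{(n)}$ is in \cite{KR}. Both upper bounds follow from a theorem of Basu, Pollack and Roy \cite{BPR}. Let $V\subset\R^\nu$ be an algebraic set of real dimension $\nu'$, defined by polynomials of degree at most $d$, and consider $s$ further polynomials of degree at most $d$. Then the subsets of $V$ on which these polynomials have prescribed signs have in total at most
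\[ d(2d-1)^{\nu-1}\sum_{j\le\nu'}\binom sj4^j \]
components. By quantifier elimination, whether two segments meet is decided by the signs of a fixed finite list of polynomials in their endpoints. So embeddedness of an $n$-gon is decided by $s=O(n^2)$ polynomials of bounded degree. Take $V=\R^{3n}$, or take $V$ to be the set of all $n$-gons with unit edges. The latter has dimension $2n$, since it is a $2n$-manifold away from the collinear polygons, which form a set of dimension at most $5$. With $\nu=3n$ and $\nu'=Dn$, the bound is at most $(Cn)^{Dn}$. This completes the proof of Theorem \ref{main}.

\section{Equilateral Open Chains}\label{chains}

An embedded polygonal arc is \emph{locked} if it cannot be straightened through embedded arcs with the same edge lengths. The known examples \cite{CJ,Biedl} use edges of different lengths, and it has been asked whether an arc with unit edges can be locked; see \cite{Biedl} and \cite[Problem 2]{AIM}. Proposition \ref{limit} settles this as well.

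By Lemmas \ref{connect} and \ref{generic}, there are embedded $\eta$-regular arcs $A_k$ with unit edges, lying within distance $1$ of $U_1$, whose nonterminal edges come within $1/k$ of every segment in $\cS(U_1)$. Suppose that all of them can be straightened. For an arc $Q$, let $\Delta_k(Q)$ be the minimum of $|gQ-A_k|$ over orientation-preserving isometries $g$. This function is continuous, and it exceeds $\delta$ on straight arcs. Stop the straightening motion when $\Delta_k$ first equals $\delta$, and let $R_k$ be an image of that arc which attains the minimum.

As in Section \ref{rigid}, a subsequence of the sets of pairs of corresponding edges converges to a set $\cR$ satisfying (R1)--(R3) for $U_1$. Let $g$ be given by Proposition \ref{limit}. As before, $p'=gp$ for every limit $(p,p')$ of corresponding interior vertices. Hence $|g(x+u)-g(x)|=1$ on a nonempty open set of pairs $(x,u)\in\R^3\times S^2$.

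Write $g=G/\lambda$ with $G$ and $\lambda$ affine. By analyticity,
\[ |\lambda(x)G(x+u)-\lambda(x+u)G(x)|^2=\lambda(x)^2\lambda(x+u)^2 \]
on all of $\R^3\times S^2$. If $\lambda$ were not constant, we could take $\lambda(x)=0\ne\lambda(x+u)$ and obtain $G(x)=0$, contradicting the invertibility of $g$. So $g$ is affine and preserves unit distances. It is therefore an isometry, and it preserves orientation because it is close to the identity.

For a limit of terminal edges, the partner is a unit segment which has the correct line and the correct interior vertex. It is also close to the original segment, so it has the correct free end. Thus $|g^{-1}R_k-A_k|\to0$, contradicting $\Delta_k(R_k)=\delta$. We have proved the following.

\begin{Thm}
There is a locked open polygonal chain in $\R^3$ all of whose edges have the same length.
\end{Thm}

\end{document}
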